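# Extensive chaos in the deterministic Lorenz-96 model

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Lorenz-96 model with large constant forcing is chaotic, and that its topological entropy grows linearly with the number of sites. For every $n\ge529$ and every $F$ above an absolute threshold, the entropy lies between $c_0nF^{5/8}$ and $\sqrt6\,nF$. The proof needs no computer assistance.

## 1. Introduction

The Lorenz-96 model [L] is

$$\dot x_j=x_{j-1}(x_{j+1}-x_{j-2})-x_j+F,\qquad j\in\mathbb Z/n .\tag{1}$$

The quadratic term conserves $|x|^2$. Hence, for $F>0$, the ball $|x|\le\sqrt n\,F$ is forward invariant and contains the global attractor. Let $h_{\rm top}(n,F)$ be the topological entropy of the flow on the attractor. By the variational principle it equals the entropy on this ball.

The model is a standard example of high-dimensional chaos, but the evidence for this has been numerical. The main known results are the following.

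* Van Kekem and Sterk [KS1, KS2] and Kerin and Engler [KE] analysed the first Hopf, Hopf–Hopf and pitchfork bifurcations. The paper [KS1] studies routes to chaos numerically. It asks which features persist for almost all $n$, and how chaos with several positive Lyapunov exponents can arise.
* Karimi and Paul [KP] found numerically that the chaos is *extensive*, meaning proportional to $n$, as Ruelle [R2] predicted for large systems.
* Bedrossian, Blumenthal and Punshon-Smith [BBP] proved that the top Lyapunov exponent is positive for $n\ge7$ when the damping is weak and the constant forcing is replaced by white noise.
* For other deterministic equations, Mielke and Zelik [MZ] and Turaev and Zelik [TZ] proved space-time chaos using arrays of weakly interacting pulses. Cadiot [C] gave a computer-assisted proof of positive entropy for a Kolmogorov flow.

I know of no earlier proof that (1) has positive entropy for any pair $(n,F)$.

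**Theorem 1.** *There are absolute constants $c_0>0$ and $F_0$ such that the following hold for every $F\ge F_0$.*

*(a) If $n=22m+3\ell$ with $1\le\ell\le m$, then $h_{\rm top}(n,F)\ge c_0\ell F^{5/8}$. The smallest such $n$ is $25$.*

*(b) For every $n\ge529$,*
$$c_0\,nF^{5/8}\le h_{\rm top}(n,F)\le\sqrt6\,nF .$$

*(c) For every $n\ge529$ there is an ergodic invariant measure with entropy at least $c_0nF^{5/8}$ and with at least $c_0nF^{-3/4}$ positive Lyapunov exponents.*

The threshold $F_0$ is independent of $n$, but it is very large and we do not compute it. The theorem does not cover the benchmark $(n,F)=(40,8)$, and it makes no claim about Lebesgue-typical initial data.

**Idea of the proof.** Sites of height about $F$, which we call spikes, cut the ring into six-site cells of amplitude $F^{1/2}$. To leading order each cell drives only the next one, and this chain has a uniformly hyperbolic equilibrium.

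Two spikes three sites apart enclose a fast tilted pendulum. The two sites before the first spike form a weakly damped oscillator, which serves as a clock. The pendulum can leave its saddle, make a loop and return, provided the clock has the right phase. Each loop in turn kicks the clock and keeps it running. We show that the clock periods in which loops occur can be prescribed independently for all the pendula.

The use of an array of localized chaotic objects follows [MZ, TZ]. We also use three classical ideas: adiabatic invariants (Kruskal, Lewis), Melnikov's energy balance, and Ważewski's shooting principle. The versions we need are proved below.

## 2. The chain of cells

For $Y\in\mathbb R^6$ and $P\in\mathbb R$, put $Y_0=P$ and $Y_{-1}=Y_7=0$, and define

$$f_j(Y,P)=Y_{j-1}(Y_{j+1}-Y_{j-2})+1\quad(1\le j\le6),\qquad h(Y)=Y_5-1/Y_6 .$$

**Lemma 2.** *There are $P_*\in(1.5,1.51)$ and $Y^*$ with*
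$$f(Y^*,P_*)=0,\qquad h(Y^*)=-P_*,\qquad Y_6^*>0,\qquad Y_4^*Y_5^*=1,$$
*and with the following property. Let $\mathcal A$ be the linearization of the chain $\mathrm dY^k/\mathrm ds=f(Y^k,h(Y^{k-1}))$, $k\in\mathbb Z$, at the equilibrium $Y^k=(-1)^kY^*$. Then the spectrum of $\mathcal A$ on $\ell^\infty$ avoids the imaginary axis.*

*Proof.* For $\xi>0$ let $P=\sqrt{\xi(2\xi+1)/(3\xi+2)}$ and

$$Y=\Big(-\frac\xi P,\ -\frac1P,\ \frac{(\xi+1)P}{\xi},\ -\frac{\xi(\xi+1)}{(3\xi+2)P},\ -\frac{2\xi+1}{(\xi+1)P},\ \frac{(\xi^2+5\xi+3)P}{\xi(\xi+1)}\Big).$$

Substitution gives $f=0$, and in particular $Y_4Y_5=1$. It also gives

$$P(P+h)=\frac{\xi(2\xi+1)}{3\xi+2}-\frac{2\xi+1}{\xi+1}-\frac{\xi(\xi+1)}{\xi^2+5\xi+3}.$$

This is negative at $\xi=3.534$ and positive at $\xi=3.535$. Fix a zero between these values. Then, within $0.001$,

$$P_*=1.504,\qquad Y^*=(-2.350,\,-0.665,\,1.930,\,-0.845,\,-1.183,\,3.113).$$

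We drop the stars and compute the transfer function of one cell. A perturbation $z\exp(\lambda s)$ with input $z_0$ and output $z_8=\nabla h\cdot z$ satisfies $z_{-1}=z_7=0$ and

$$z_{j+1}=z_{j-2}+\lambda z_j/Y_{j-1}+z_{j-1}/Y_{j-1}^2\qquad(1\le j\le7).$$

Let $z',z''$ solve this recurrence with $(z_{-1},z_0,z_1)=(0,1,0)$ and $(0,0,1)$ respectively. Put $\mathcal D_j=Y_0\cdots Y_{j-1}z''_{j+1}$ and $\mathcal U_j=z'_jz''_{j+1}-z'_{j+1}z''_j$. Then

$$\mathcal D_j=\lambda\mathcal D_{j-1}+\frac{Y_{j-2}}{Y_{j-1}}\mathcal D_{j-2}+Y_{j-3}Y_{j-2}Y_{j-1}\mathcal D_{j-3},\qquad
\mathcal U_j=\mathcal U_{j-3}-\frac{\lambda\,\mathcal U_{j-2}}{Y_{j-2}}-\frac{\mathcal U_{j-1}}{Y_{j-1}^2}.$$

The initial values at $j=-1,0,1$ are $0,1,\lambda$ for $\mathcal D_j$ and $0,1,-Y_0^{-2}$ for $\mathcal U_j$. Since $Y_0\cdots Y_5=\xi+1$, the transfer function is $\mathcal N/\mathcal D$, where $\mathcal N=-(\xi+1)\mathcal U_7$ and $\mathcal D=\mathcal D_6$ is the characteristic polynomial of the cell. The recurrences give the following, with every coefficient correct within $0.02$.

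| $j$ | $\mathcal D_j$ | $\mathcal U_{j+1}$ |
|---|---|---|
| 1 | $\lambda$ | $0.08-0.66\lambda$ |
| 2 | $\lambda^2-0.64$ | $0.82+1.32\lambda$ |
| 3 | $\lambda^3+2.89\lambda+2.35$ | $-0.66-0.23\lambda-\lambda^2$ |
| 4 | $\lambda^4+2.55\lambda^2+5.36\lambda+0.22$ | $1.01-0.76\lambda+0.72\lambda^2$ |
| 5 | $\lambda^5+0.27\lambda^3+6.45\lambda^2-6.39\lambda-6.06$ | $0.10+1.08\lambda-0.79\lambda^2-1.18\lambda^3$ |

$$\mathcal D=\lambda^6+0.98\lambda^4+8.38\lambda^3-4.56\lambda^2+3.36\lambda+4.69,\qquad
\mathcal N=-3.30\lambda^3+7.09\lambda^2-2.30\lambda+3.05 .$$

For imaginary $\lambda$ put $x=|\lambda|^2$. Allowing for the rounding errors,

$$\begin{aligned}|\mathcal D|^2-|\mathcal N|^2&\ge12+90x-63x^2+57x^3-9x^4-3x^5+x^6\\
&=12+x(90-63x+12x^2)+x^3\big((x-3)^2(x+3)+18\big)>0 .\end{aligned}$$

For odd cells, $\lambda$ is replaced by $-\lambda$. Grouping the cells in pairs makes $\mathcal A$ a convolution operator. Its $12\times12$ symbol $\mathcal A(\vartheta)$ has characteristic polynomial

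$$\mathcal D(\lambda)\mathcal D(-\lambda)-\exp(i\vartheta)\,\mathcal N(\lambda)\mathcal N(-\lambda),$$

which has no imaginary zero. So for imaginary $\lambda$ the matrix $(\lambda-\mathcal A(\vartheta))^{-1}$ is smooth in $\vartheta$. Its Fourier coefficients are summable, and they define an inverse of $\lambda-\mathcal A$ on $\ell^\infty$. ∎

The stable and unstable spectral projections $Z\mapsto Z^s,Z^u$ of $\mathcal A$ commute with the shift by two. They therefore restrict to $2m$-periodic sequences, with bounds and exponential rates independent of $m$. On the unstable subspace we use the norm

$$\|Z\|_*=\int_0^\infty\|\exp(-s\mathcal A)Z\|_\infty\,\mathrm ds .$$

It is equivalent to $\|Z\|_\infty$ uniformly in $m$, and its derivative along the linear flow is $\|Z\|_\infty$.

## 3. Units and their fastest oscillations

Write

$$F=N^8,\qquad \mu=1/N,\qquad \eta=\mu^2,\qquad L=\log N,\qquad s=N^4t,\qquad \tau=N^7t .$$

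We first fix a small $\gamma>0$ and then take $N$ large. The constants $C$ and those in $O(\cdot)$ and $\asymp$ are absolute. In particular, they do not depend on $n$ or $\gamma$. The symbol $o(1)$ denotes a quantity made uniformly small by these two choices.

Let $n=22m+3\ell$. Divide the ring into $2m$ consecutive *units*, indexed by $k\in\mathbb Z/2m$. Choose $\ell$ of the odd units to be *long*, and let all other units be *short*. Name the sites as follows:

$$\text{short: }(y_1,\dots,y_6,\ e,\ q,\ F+a,\ v,\ p),\qquad
\text{long: }(y_1,\dots,y_6,\ e,\ q,\ F+a,\ b,\ c,\ F+d,\ v,\ p).$$

In a short unit we set $c=q$ and $d=a$. Superscripts $-$ and $+$ refer to the previous and next unit. With $y_{-1}=v^-$, $y_0=p^-$ and $y_7=e$, system (1) reads

$$\begin{aligned}
\dot y_j&=y_{j-1}(y_{j+1}-y_{j-2})-y_j+F,\\
\dot e&=y_6(q-y_5)-e+F,&\dot q&=e(F+a-y_6)-q+F,\\
\dot v&=(F+d)(p-c)-v+F,&\dot p&=-v(F+d-y_1^+)-p+F .
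\end{aligned}$$

In a short unit, $\dot a=q(v-e)-a$. In a long unit, with $\Delta=d-a$,

$$\dot a=q(b-e)-a,\quad \dot b=(F+a)(c-q)-b+F,\quad \dot c=b\Delta-c+F,\quad \dot d=c(v-b)-d .$$

The pair $(v,p)$ oscillates with frequency about $F$. We call all other variables *slow*, and use $c-q$ in place of $c$ as a coordinate.

At each time a long unit will be either *quiet* or *active*. Short units are never active. We assign the following weights.

| $F$ | $y_j,\ q$ | $e$ | $a,\ d$ | $b,\ c-q$ (quiet) | $b,\ c-q$ (active) |
|---|---|---|---|---|---|
| 8 | 4 | 1 | 6 | 3, 2 | 7, 6 |

Let $O_i$ denote a polynomial in the slow variables and $F^{\pm1}$ whose monomials have weight at most $i$. The degrees, coefficients and number of monomials will always be bounded absolutely. Thus $O_i=O(N^i)$ whenever each variable is $O(N^{\text{weight}})$. Put $\kappa=5$ for an active unit and $\kappa=1$ otherwise.

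We seek an approximately invariant graph $v=V$, $p=c+R$, working on the periodic extension of the ring to $\mathbb Z$. Let $\mathcal L$ denote differentiation along the slow equations after this substitution in every unit. Invariance means

$$FV=F-c-R-\mathcal L(c+R)-(d-y_1^+)V,\qquad FR=\mathcal LV+V-F-dR .\tag{2}$$

**Lemma 3.** *There are polynomials $V,R$ for each unit such that the following hold for every choice of active units.*

1. *$V=O_\kappa$, $R=O_{\kappa-1}$, and (2) holds up to $O_{-17}$. The operator $\mathcal L$ raises weights by at most $7$.*
2. *Monomials of $V,R$ containing a variable outside the stretch from $y_3$ to $y_4^+$ have weight at most $\kappa-8$.*
3. *Monomials containing a variable of a later unit have weight at most $\kappa-4$ in $V$, at most $\kappa-5$ in $R$, and at most $\kappa-6$ in $V-y_1^+V/F$.*
4. *In a short unit, $V=-e+O_{-1}$. In an active unit, $V=b\Gamma+O_1$, where*
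$$\Gamma=-\Delta/F+(d\Delta+\Delta^2-3c^2)/F^2-b^2\Delta/F^3 .$$

*Proof.* Start from $V=R=0$. Obtain each new iterate by inserting the previous one in the right sides of (2) and dividing by $F$. This procedure does not involve the weights.

(1) Suppose $V=O_\kappa$ and $R=O_{\kappa-1}$. Inspection of the slow equations shows that $\mathcal L$ raises weights by at most $7$. Also, $\mathcal Lc=O_{\kappa+8}$ does not depend on $V,R$. So the bounds persist under iteration.

Changing $V,R$ by $O_{\kappa-i}$ changes $\mathcal L$ by a derivation that raises weights by at most $7-i$. It therefore changes the next iterate by $O_{\kappa-i-1}$. We take the thirtieth iterate.

(2) Give depth $0$ to the slow variables from $y_5$ to $y_3^+$, depth $1$ to $y_3,y_4,y_4^+$, and depth $2$ to all others. We show by induction on the iterate that monomials containing a variable of depth $i$ have weight at most $\kappa-4i$.

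The operator $\mathcal L/F$ lowers weights. It can increase the depth of a monomial in only two ways.

* It may act on one of $y_3,\dots,y_6,y_3^+,y_4^+$. Then the depth rises by at most one, and the weight falls by at least $4$.
* It may act on one of $d,y_1^+,y_2^+$ and insert this unit's $V$ or $R$. Then the induction hypothesis supplies the required loss of weight.

(3) Call such monomials *forward*. If a variable $x$ is not forward, the forward monomials of $\mathcal Lx$ come from $V,R$ of the present or earlier units. By induction, their weight exceeds that of $x$ by at most $3$.

Hence the forward part of $\mathcal LV/F$ is $O_{\kappa-5}$, and those of $\mathcal LR/F$ and $dV/F$ are $O_{\kappa-6}$. The polynomial $\mathcal Lc$ has no forward part, and $y_1^+V/F=O_{\kappa-4}$. This closes the induction.

(4) In a short unit, $F-q-\mathcal Lq=-e(F+a-y_6)$, which gives the claim. In an active unit,

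$$\mathcal Lb=Fc+O_{12},\qquad\mathcal Lc=b\Delta+O_8,\qquad\mathcal L\Delta=-bc+O_{11}.$$

So (2) gives $V=-b\Delta/F+O_3$, and then $R=c(b^2-F\Delta)/F^2+O_2$. Now insert both in $FV=-b\Delta-\mathcal LR-dV+O_9$. ∎

Put $\zeta=(v-V,\ p-c-R)$.

**Lemma 4.** *Suppose that in all units the slow variables are $O(N^{\text{weight}})$ and $|\zeta|\le N^{-10}$. Then each unit has a function $\rho\asymp|\zeta|$ satisfying*
$$\dot\rho\le\tfrac12\Lambda\rho+CN^{-11}.$$
*Here $\Lambda=bc\,(\Gamma/F-\partial_d\Gamma)+O_1$ if the unit is active, and $\Lambda=-2+O_{-1}$ otherwise.*

*Proof.* Among the slow equations, a unit's $\zeta$ enters only those for $d,y_1^+,y_2^+$, with coefficients $O(N^6)$. By Lemma 3(2), the derivatives of $V,R$ with respect to the corresponding variables of any other unit are $O_{-7}$. Hence $\dot\zeta=\mathcal M\zeta+O(N^{-11})$, where

$$\mathcal M=\begin{pmatrix}-1&F+d\\-(F+d-y_1^+)&-1\end{pmatrix}
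-\frac{\partial(V,R)}{\partial(d,y_1^+,y_2^+)}\begin{pmatrix}c&0\\-c-R&y_2^+-V\\0&-y_1^+\end{pmatrix}.$$

Define

$$\Lambda=\operatorname{tr}\mathcal M=-2-c\,\partial_dV+(c+R)\partial_{y_1^+}V-(y_2^+-V)\partial_{y_1^+}R+y_1^+\partial_{y_2^+}R .$$

By Lemma 3(3), $\partial_{y_1^+}V=V/F+O_{\kappa-10}$, and both derivatives of $R$ here are $O_{\kappa-9}$. Together with Lemma 3(1) and 3(4), this gives the stated forms of $\Lambda$.

The traceless part of $\mathcal M$ is $\mathcal M_0=FJ+O_6$, where $J=\begin{pmatrix}0&1\\-1&0\end{pmatrix}$. We construct a symmetric matrix $S=\mathrm{Id}+O_{-2}$ with

$$\mathcal T:=\mathcal LS+\mathcal M_0^TS+S\mathcal M_0=O_{-1}.$$

Suppose that $\mathcal T=O_i$ and $\det S=1+O_{i-8}$, with $i\le6$. This holds for $S=\mathrm{Id}$ and $i=6$. The identity $\operatorname{tr}(\operatorname{adj}(S)\,\mathcal T)=\mathcal L\det S$ gives $\operatorname{tr}\mathcal T=O_{i-1}$.

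The map $S_1\mapsto J^TS_1+S_1J$ is invertible on traceless symmetric matrices. Choose $S_1=O_{i-8}$ so that $F(J^TS_1+S_1J)$ cancels the traceless part of $\mathcal T$, and add it to $S$. Then multiply the new $S$ by $1-\frac12(\det S-1)$. Both conditions now hold with $i-1$ in place of $i$.

Seven steps suffice, and the resulting $S$ does not depend on the choice of active units. Along the true solution, $\dot S=\mathcal LS+O(N^{-10})$. So $\rho=(\zeta^TS\zeta)^{1/2}$ has the stated property. ∎

## 4. The shooting problem

### Coordinates

In each unit put

$$Y=y/N^4,\qquad P=p^-/N^4,\qquad \alpha=1+a/F,\qquad X=\frac{q/N^4-h(Y)}{\eta},\qquad \nu=e+1 .$$

Let $\omega=\sqrt{Y_6^*}$. In even units put $w_\pm=\nu\pm\omega X$. In odd units put

$$(\omega X,\nu)=r(-\cos\phi,\ \sin\phi).$$

In long units, the *phase* $\phi$ is lifted continuously to $\mathbb R$. There we also put

$$\bar b=b/N^7,\quad(\bar a,\bar c,\bar d,\bar q)=(a,c,d,q)/N^6,\quad D=\bar d-\bar a,\quad u_\pm=\bar c-\bar q\pm\bar b\sqrt{D/\alpha}.$$

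Let $\hat Y$ be $Y$ with its first component replaced by $Y_1-(p^-)^2/(2N^{12})$. Along a solution define $E,\chi,Z$ by

$$E^k=\frac{\mathrm d\hat Y^k}{\mathrm ds}-f(\hat Y^k,h(\hat Y^{k-1})),\qquad \frac{\mathrm d\chi}{\mathrm ds}=-\chi+E,\qquad Z^k=\hat Y^k-(-1)^kY^*-\chi^k,$$

with $\chi(0)=\hat Y(0)-Y(0)$.

### Initial data

Let $\Sigma$ be the product of the following factors: the closed $\|\cdot\|_*$-unit ball of the unstable subspace, with coordinate $\sigma_*$, and one interval $[-1,1]$, with coordinate $\sigma_k$, for each even unit and each long unit.

For $\sigma\in\Sigma$ take these initial data:

* In all units, $Y^k=(-1)^kY^*+\gamma^4\sigma_*^k$ and $\zeta=0$. Thus $Z(0)=\gamma^4\sigma_*$.
* In even units, $a=0$, $w_-=0$ and $w_+=\gamma^2\sigma_k$.
* In short odd units, $a=X=\nu=0$.
* In long units, $r=\gamma$, $\phi=0$, $D=\sqrt{2P_*}$, $\bar a+\bar d=0$, $u_-=0$ and $u_+=\mu^4\sigma_k$.

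### Modes

A long unit starts quiet. When $u_+$ reaches $\mu^4$, a *loop* starts, and we define $\theta=\int b\,\mathrm dt$ from that moment. The loop ends when $\theta$, having exceeded $\pi$, returns to $\mu^2$. A *tail* follows and lasts until $u_-=\mu^4$. Then the unit is quiet again.

A loop together with its tail is a *burst*. The unit is active during bursts.

### Schedules and failures

Let $M=\lfloor NL/\gamma\rfloor$. A *schedule* assigns to each long unit a sequence of target phases

$$\Theta_j=2\pi(2jM+i_j),\qquad i_j\in\{1,\dots,M\},\quad j\ge1 .$$

Fix a schedule. Each *failure* below belongs to one factor of $\Sigma$ and has a *direction*, which is a unit vector in that factor.

* The cells fail, in direction $Z^u/\gamma^4$, when $\|Z^u\|_*=\gamma^4$.
* An even unit fails in direction $\pm1$ when $w_+=\pm\gamma^2$.
* A long unit can fail in three ways. Loops and tails include their endpoints.
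  * *Escape.* It fails in direction $-1$ if $u_+=-\mu^4$ while quiet. It fails in direction $\pm1$ if $\pm u_+\ge\mu^4$ at the end of a loop or during a tail.
  * *Early*, in direction $+1$. During its $j$th loop, which started at phase $\phi_0$, we have $\phi-\phi_0\ge\phi_0-(\Theta_j-1)$.
  * *Late*, in direction $-1$. The phase reaches $\Theta_j+1$ no later than the end of the $j$th loop.

A loop starting at $\phi_0\le\Theta_j-1$ fails at once. The form of the early rule makes the failure time continuous across that threshold.

### The a priori bounds

We use the following conditions, with sup norms in (H2).

* **(H1)** $|\zeta|\le N^{-10}$.
* **(H2)** $|\hat Y^k-(-1)^kY^*|\le\gamma^3$ and $|Y|\le100$.
* **(H3)** $|w_\pm|\le2\gamma^2$ in even units, $r\le\gamma^{1/2}$ in odd units, and $r\ge\gamma^{3/2}$ in long units.
* **(H4)** $|a|,|c|,|d|\le10N^6$ and $|b|\le10N^7$. In quiet long units, $1\le D\le2$, $|\bar a+\bar d|\le1$ and $|u_\pm|\le2\mu^4$.

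These conditions hold strictly at $t=0$. They imply the hypotheses of Lemma 4, and also $e=O(1)$.

**Proposition 5.** *Conditions (H1)–(H4) hold strictly up to and including the first failure time. Up to that time, all threshold crossings of $u_\pm,\theta,\phi,w_+$ and $\|Z^u\|_*$ that define mode changes or failures are transversal.*

## 5. Proof of Proposition 5

Assume that (H1)–(H4) hold and that there is no failure on $[0,T)$. By continuity it suffices to obtain strict bounds on $[0,T]$. All statements below refer to this interval.

### 5.1. The phase

Let $\partial=f(Y,P)\cdot\nabla_Y$, and put

$$h_1=\partial h=Y_4(Y_6-Y_3)+1+(1-Y_4Y_5)/Y_6^2 .$$

With $'=\mathrm d/\mathrm ds$, the exact equations are

$$\begin{gathered}
Y_j'=f_j(Y,P)-\eta^2Y_j-\delta_{j1}\eta^2Pv^-+\delta_{j6}\eta^2Y_5e,\\
\eta X'=\beta e-B-\eta^3X,\qquad \eta e'=Y_6X-\eta^3e,
\end{gathered}\tag{3}$$

where

$$\beta=\alpha-\eta^2(Y_6+Y_5/Y_6^2),\qquad B=h_1-1-2\eta^2/Y_6 .$$

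We have $h_1=O(\gamma^3)$ and $\beta=1+O(\eta)$. Hence

$$\eta X'=\nu+O(\gamma^3),\qquad \eta\nu'=(-1)^k\omega^2X+O(\gamma^3).$$

In even units this gives $\eta w_\pm'=\pm\omega w_\pm+O(\gamma^3)$. So $|w_\pm|\le\gamma^2$ until failure, and the failure is transversal.

In long units it gives $\dot\phi=N^6(\omega+o(1))$. A $j$th loop that does not fail at once starts within phase distance $1$ of $\Theta_j$. So the waiting times before and between such loops are $\asymp T_0$, where

$$T_0=\mu^6M\asymp\mu^5L/\gamma .\tag{4}$$

By the late rule, no wait can exceed $CT_0$.

### 5.2. Bursts

In this subsection $'=\mathrm d/\mathrm d\tau$. In a long unit put $K=\bar b^2/2$ and $W=(K,\bar c,\bar a,\bar d,\bar q)$. Lemma 3(4), whose error bound remains valid at quiet times, gives

$$\bar b'=\alpha(\bar c-\bar q)+O(\mu^6),\qquad W'=\bar b\,G(W)+\mu^5(0,1,0,0,\nu)+O(\mu^6).\tag{5}$$

Here $\alpha=1+\mu^2\bar a$ and

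$$G(W)=\big(\alpha(\bar c-\bar q),\ D,\ \bar q,\ -\bar c(1+\mu^2D)+\mu^4\bar c(\bar dD+D^2-3\bar c^2-2KD),\ 0\big).$$

Also $\bar q=\mu^2(P_*+o(1))>0$. While $D\asymp1$ and $u_\pm=O(\mu^2)$, we have $D',\alpha'=O(\mu^4)$, and therefore

$$u_\pm'=\pm\sqrt{\alpha D}\,u_\pm+O(\mu^5).\tag{6}$$

So $|u_\pm|\le\mu^4$ at quiet times, and the threshold crossings of $u_\pm$ are transversal.

**Lemma 6.** *Let the subscript $0$ denote values at the start of a burst.*

1. *The burst lasts $O(L)$ in $\tau$. During it, $|\bar a|,|\bar b|,|\bar c|,|\bar d|<5$ and $\int|\bar c|\,\mathrm d\tau=O(1)$. A complete loop contains a time with $\bar b\ge1$, and it ends transversally.*
2. *Throughout the burst, $\bar a-\bar a_0=\bar q_0\theta+O(\mu^5L)$ and $\theta\ge-C\mu^4$. Over a complete burst, $\int\theta\,\mathrm d\tau\asymp L$.*
3. *Over a complete burst, $\bar a,\bar d,\bar c^2$ change by $O(\mu^5L)$, and $\int\Lambda\,\mathrm dt=O(\mu^6L)$. Over any part of a burst, $\int\Lambda\,\mathrm dt=O(\mu^2L)$.*
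4. *If $|\phi_0-(\Theta_j\pm1)|\le0.1$, then $\mp u_+>\mu^4$ at the end of the loop.*

*Proof.* Measure $\tau$ from the start of the burst. We work while $|\theta|\le7$ and $\tau\le L^2$, and will see that neither limit is reached.

*Step 1: reduction to a pendulum.* Let $\Phi^\theta$ be the flow of $G$. On bounded sets, $G$ and its derivatives are within $O(\mu^2)$ of those of a linear field. Put $I=\Phi^{-\theta}(W)$. Since $\theta'=\bar b$, equation (5) gives

$$I'=\nabla\Phi^{-\theta}(W)\,\mu^5(0,1,0,0,\nu)+O(\mu^6),\qquad W=\Phi^\theta(W_0)+O(\mu^5\tau).\tag{7}$$

Along $\Phi^\theta(W_0)$ we have

$$\bar c=D_0\sin\theta+O(\mu^2),\qquad D=D_0\cos\theta+O(\mu^2),\qquad \bar a=\bar a_0+\bar q_0\theta .$$

Let $U(\theta)$ be the $K$-component of $\Phi^\theta(W_0)$. Then $U=D_0(1-\cos\theta)+O(\mu^2)$ in $C^2$, with $U(0)=O(\mu^8)$ and $U_\theta(0)=O(\mu^4)$.

Direct differentiation shows that both

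$$\tfrac12(\bar c+\bar q)^2+\tfrac12D^2-\tfrac13\mu^2D^3\qquad\text{and}\qquad K/\alpha+D-\tfrac12\mu^2D^2+2\bar q\theta$$

have $\theta$-derivative $O(\mu^4)$ along this orbit. At $\theta=2\pi$ the first gives $D=D_0+O(\mu^4)$. The second then gives

$$U(2\pi)=-4\pi\bar q_0+O(\mu^4).$$

By (5) and (7), the true solution satisfies

$$\tfrac12\theta'^2=U(\theta)+O(\mu^5L^2),\qquad \theta''=U_\theta(\theta)+O(\mu^5L^2).$$

*Step 2: the loop.* By (6), $u_+$ grows exponentially from $\mu^4$ to $\mu^2$ in time $O(L)$. Meanwhile $|u_-|\le\mu^4$ and $\theta'\ge0$. At the end of this stage, $\theta\asymp\theta'\asymp\mu^2$. For $\mu^2/C\le\theta\le\pi$ we have $U\asymp\theta^2$, so $|\theta'|\asymp\theta$.

For $\psi=2\pi-\theta\in[0,\pi]$,

$$U=D_0(1-\cos\psi)-4\pi\bar q_0+O(\mu^2\psi+\mu^4).$$

Hence $\psi\ge\mu/C$ throughout, and $|\psi'|\asymp\psi$ when $\psi\ge C\mu$. In the remaining range, $\psi'=O(\mu)$ and $\psi''\asymp\mu$.

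So $\theta$ increases to a value $2\pi-\psi$ with $\psi\asymp\mu$, turns around in time $O(1)$, and decreases transversally to $\mu^2$. The loop lasts $\asymp L$, with

$$\int\theta\,\mathrm d\tau\asymp L,\qquad\int|\sin\theta|\,\mathrm d\tau=O(1).$$

At the first passage through $\pi$, $\bar b=2\sqrt{D_0}+o(1)>1$. At the end of the loop, $u_-\asymp\mu^2$.

*Step 3: the tail.* Here $|u_+|\le\mu^4$, and by (6), $u_-$ decays to $\mu^4$ in time $O(L)$. Thus $\theta=O(\mu^2)$, and (7) gives

$$\tfrac12(u_++u_-)=\bar c-\bar q=(D_0+o(1))\theta+O(\mu^4).$$

So $\theta\ge-C\mu^4$ in the tail, and $\theta=O(\mu^4)$ at its end. This proves (1) and (2).

Near $\theta=0$, the $\bar a$- and $\bar d$-components of $G$ and the value of $\bar c$ are $O(\mu^2)$. So (7) gives the changes stated in (3).

By Lemma 4, $\mu^7\Lambda=\mu^2\theta'\,\Xi(W)+O(\mu^6)$ for a polynomial $\Xi$ with bounded coefficients. This gives the bound over part of a burst. Over a complete burst, (7) gives

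$$\int\Lambda\,\mathrm dt=\mu^2\int_0^{\theta_{\rm end}}\Xi(\Phi^\theta W_0)\,\mathrm d\theta+O(\mu^7L^2+\mu^6L)=O(\mu^6L).$$

*Step 4: the energy balance.* The function

$$u_+u_-=(\bar c-\bar q)^2-2DK/\alpha$$

has derivative $O(|K|)$ along $G$. At the end of the loop, $W=\Phi^{\mu^2}(I)$ with $I=W_0+O(\mu^5L)$. Along the orbit segment joining $I$ to $W$ we have $K=O(\mu^4)$. Therefore

$$u_+u_-=-(2D_0+o(1))\,I_K+O(\mu^6),$$

where $I_K$ is the $K$-component of $I$.

For the linear field, the $K$-component of $\Phi^{-\theta}(W)$ is

$$K-(\bar c+\bar q)\sin\theta+D(1-\cos\theta)+2\bar q\theta .$$

So (7) gives

$$I_K'=\mu^5\big(2\nu\theta-(1+\nu)\sin\theta\big)+O(\mu^6).$$

By §5.1, $\nu$ and $\phi$ vary by $O(\mu L)$ during a burst. Hence, at the end of the loop,

$$I_K=\mu^5\Big(2\nu_0\int\theta\,\mathrm d\tau+O(1)\Big).$$

Under the hypothesis of (4), $\pm\nu_0\ge\gamma^{3/2}/2$. Since $L$ is large and $u_-\asymp\mu^2$, we obtain $\mp u_+\ge\gamma^{3/2}L\mu^3/C>\mu^4$. ∎

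### 5.3. Conditions (H1) and (H4)

By (4), Lemma 4 and Lemma 6(3),

$$\int_{t_1}^{t_2}\Lambda\,\mathrm dt\le1-(t_2-t_1)\qquad(t_1\le t_2).$$

Since $\zeta(0)=0$, Lemma 4 gives $\zeta=O(N^{-11})$. This improves (H1).

In short units, $\dot a=-a+O(N^5)$, so $a=O(N^5)$. In long units we have the exact identities

$$\begin{aligned}\tfrac{\mathrm d}{\mathrm dt}(a+d)&=-(a+d)-b(c-q)+cv-qe,\\
\tfrac{\mathrm d}{\mathrm dt}(\Delta^2+2c^2)&=-2(\Delta^2+2c^2)+4cF+2\Delta\big(b(c-q)+cv+qe\big).\end{aligned}$$

At quiet times, $b(c-q)$, $cv$ and $qe$ are $O(N^5)$. Hence

$$\tfrac{\mathrm d}{\mathrm dt}(\bar a+\bar d)=-(\bar a+\bar d)+o(1),\qquad \tfrac{\mathrm d}{\mathrm dt}(D^2+2\bar c^2)=-2(D^2+2\bar c^2)+4P_*+o(1).$$

Each burst changes these two quantities by $O(\mu^5L)=O(\gamma T_0)$, and bursts are $\asymp T_0$ apart. So at all quiet times, including the end of each burst,

$$\bar a+\bar d=o(1),\qquad D^2=2P_*+o(1).$$

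Together with (6) and Lemma 6(1), this improves (H4).

### 5.4. The amplitude of the clock

Consider an odd unit, and let $'=\mathrm d/\mathrm ds$ again. The previous unit is even and short. So $(Y,P)=-(Y^*,P_*)+O(\gamma^3)$ and $Y'=O(\gamma^3)$. By Lemma 3(4),

$$P'=\dot p^-/F=\nu^-+O(\mu)=O(\gamma^2).$$

Suppose first that the unit is not active. Then $\alpha'=O(\mu^5)$, so $\beta'=O(\eta^2\gamma^3)$.

Put $h_2=\partial h_1$, which does not involve $P$, and $h_3=\partial(h_2/Y_6)$. Because $Y_4^*Y_5^*=1$, we have $Y_5\,\partial_{Y_6}h_1=1+O(\gamma^3)$. So (3) gives

$$B'=h_2+\eta^2(e+\text{const})+O(\eta^2\gamma^3).$$

Therefore $e_1=e-B/\beta=\nu+O(\gamma^3)$ satisfies, for an absolute constant $k_0$,

$$X'=\frac\beta\eta e_1-\eta^2X,\qquad e_1'=\frac{Y_6}\eta X-2\eta^2e_1-\frac{h_2}\beta+\eta^2k_0+O(\eta^2\gamma^3).$$

Now set

$$X_1=X-\eta\,\frac{h_2/\beta-\eta^2k_0}{Y_6},\qquad e_2=e_1-\eta^2\frac{h_3}{\beta^2}.$$

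Then $(X_1,e_2)=(X,\nu)+O(\gamma^3)$. Using $h_3'=O(\gamma^2)$, we get

$$X_1'=\frac\beta\eta e_2-\eta^2X_1+O(\eta^3),\qquad e_2'=\frac{Y_6}\eta X_1-2\eta^2e_2+O(\eta^2\gamma^2).\tag{8}$$

Here $Y_6<0$. Define

$$g=|Y_6|^{-1/2},\qquad g_1=\frac{\mathrm dg}{\mathrm dY_6}\big(f_6-\eta^2(Y_5+Y_6)\big),\qquad g_2=\partial g_1 .$$

By (3), $g'=g_1+O(\eta^2|\nu|)$, $g_1'=g_2+O(\eta^2)$ and $g_2'=O(\gamma^3)$. Define the adiabatic amplitude $A\asymp|(X_1,e_2)|$ by

$$A^2=g\beta e_2^2+\frac{X_1^2}g-\eta g_1X_1e_2+\frac{\eta^2g_2}{2\beta}X_1^2 .$$

When we differentiate using (8), the terms of orders $\eta^{-1}$, $1$ and $\eta$ cancel. What remains is

$$(A^2)'=-\eta^2\big(4g\beta e_2^2+2X_1^2/g\big)+o(1)\,\eta^2A^2+O(\eta^2\gamma^2A).$$

In the original time this gives

$$-3A-C\gamma^2\le\dot A\le-\tfrac12A+C\gamma^2 .\tag{9}$$

For a short odd unit it follows that $r=O(\gamma^2)$.

During a burst, use the same definitions with $\alpha$ frozen at $\alpha_0$. The only change in (8) is an extra term $e(\bar a-\bar a_0)$ in $X_1'$.

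In a burst the phase is within $1.1$ of $2\pi\mathbb Z$, and $r\ge\gamma^{3/2}$. So $-\partial A/\partial X_1\asymp1$. Also $e=-1+o(1)$. By Lemma 6(2), over a complete burst the extra term therefore *increases* $A$ by an amount

$$\asymp\mu^3\bar q_0\int\theta\,\mathrm d\tau\asymp\mu^5L\asymp\gamma T_0 .$$

Over part of a burst its contribution is $O(\gamma T_0)$. Unfreezing $\alpha$ at the end of the burst changes $A$ by only $O(\mu^7L)$, by Lemma 6(3).

So $A$ obeys (9), apart from positive increments $\asymp\gamma T_0$ at intervals $\asymp T_0$. Since $A(0)\asymp\gamma$, integration gives $A\asymp\gamma$ at all times. Hence $r\asymp\gamma$ in long units. This improves (H3).

### 5.5. The cells

With $p,v,d$ taken from the previous unit,

$$\tfrac{\mathrm d}{\mathrm dt}\big(y_1-p^2/(2F)\big)=py_2+F-y_1+pv(d-y_1)/F+p^2/F-p .$$

If the previous unit is not active, then $P=h(Y^-)+O(\eta)$, and this identity and (3) give $E=O(\eta)$. If it is active, then $p=c+O(N^4)$ and $v=O(N^5)$, and they give $E=O(1+N^2|\bar c^-|)$.

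By Lemma 6(1), each burst contributes $O(\mu)$ to $\int|E|\,\mathrm ds$. By (4), an $s$-interval of length one meets $O(N\gamma/L)$ bursts of a given unit. Hence $\chi=O(1/L)$. For large $N$, condition (H2) now yields

$$\frac{\mathrm dZ}{\mathrm ds}=\mathcal AZ+O(\gamma^6)$$

in the sup norm. Thus $Z^s=O(\gamma^6)$, and $\|Z^u\|_*$ increases strictly whenever it is near $\gamma^4$. Until failure we therefore have $\hat Y^k-(-1)^kY^*=O(\gamma^4)$. Lemma 6(1) then gives $|Y|<20$.

This improves (H2) and proves Proposition 5. ∎

## 6. Every schedule is realized

**Proposition 7.** *For every schedule there is $\sigma\in\Sigma$ whose solution never fails.*

*Proof.* Suppose that every $\sigma$ has a finite first failure time $t_*(\sigma)$. Let $\mathcal C(\sigma)\subset\Sigma$ be the convex hull of the directions of all failures at that time.

*First, $0\notin\mathcal C(\sigma)$.* It suffices to show that no long unit fails in both directions at once. The phase changes by $O(\mu L)$ in a burst. So an early failure occurs at a phase at most $\Theta_j-1+o(1)$, and it cannot coincide with a late failure.

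Opposite directions could otherwise arise only if an early or late failure coincided with an escape at the end of a loop. In that case $\phi_0=\Theta_j-1+o(1)$ or $\phi_0=\Theta_j+1+o(1)$, respectively. By Lemma 6(4), the escape then has the same direction as the other failure.

*Second, $\mathcal C$ has closed graph.* Fix $\sigma$, and apply the rules to each factor separately for a short time beyond $t_*(\sigma)$. There are finitely many mode changes up to $t_*(\sigma)$, and all are transversal. So they persist, at nearby times, for nearby parameters.

The failure conditions are closed. Hence a factor that has not failed by $t_*(\sigma)$ survives a little longer for all nearby parameters.

A factor that fails at $t_*(\sigma)$ also fails for nearby parameters, at a nearby time and in a nearby direction. This follows from transversality unless the failure coincides with a mode change. The coincidences are as follows.

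* *At the start of a loop.* The failure is early or late. It persists because $\phi$ increases strictly and the early threshold depends continuously on $\phi_0$.
* *At the end of a loop.* If there is an early or late failure, Lemma 6(4) gives an escape in the same direction, with strict inequality. Nearby solutions suffer one failure or the other. If there is only an escape, then by (6) nearby solutions escape in the same direction at the end of the loop or just afterwards.
* *At the end of a tail.* Nearby solutions reach the same level $u_+=\pm\mu^4$, either in the tail or just after it. After the tail, the level $-\mu^4$ is still an escape. The level $+\mu^4$ starts a loop that fails at once as early. The direction is unchanged in both cases.

So $t_*$ is continuous and $\mathcal C$ has closed graph.

*Finally*, let $\Pi$ be the radial retraction onto the unit ball in each factor. The map

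$$(\sigma,z)\longmapsto\{\Pi(\sigma-z)\}\times\mathcal C(\sigma)$$

on the compact convex set $\Sigma\times\Sigma$ has closed graph and nonempty convex values. By Kakutani's fixed point theorem, there are $\sigma$ and $z\in\mathcal C(\sigma)$ with $\sigma=\Pi(\sigma-z)$.

Choose a factor $i$ with $z_i\ne0$. The fixed point equation forces $\sigma_i$ to be a unit vector and $z_i$ to be a negative multiple of $\sigma_i$. But if $\sigma_i$ is a unit vector, factor $i$ fails at time zero in direction $\sigma_i$. So $z_i$ is a positive multiple of $\sigma_i$, a contradiction. ∎

## 7. Proof of Theorem 1

**(a)** Choose one solution from Proposition 7 for each schedule. These solutions stay in the ball $|x|\le\sqrt n\,F$, because at most two sites of each unit are $F(1+o(1))$ and the others are $o(F)$. In each long unit, the $j$th loop takes place at phases within $1$ of $\Theta_j$, and it ends by time $CjT_0$.

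By uniform continuity on the region (H1)–(H4), there is $\varepsilon=\varepsilon(F)>0$ with the following property. If two of these solutions stay $\varepsilon$-close on $[0,T]$, then in each long unit their lifted phases differ by less than $1$, and their values of $\bar b$ differ by less than $1/2$.

During the $j$th loop of the first solution there is a time with $\bar b\ge1$. If this time lies in $[0,T]$, the second solution has $\bar b\ge1/2$ then, so it is also in a loop. The target phases of these two loops differ by at most $3$. They are multiples of $2\pi$, so they are equal. The target phase determines both $j$ and $i_j$.

Schedules that differ in their first $j$ entries therefore give $(CjT_0,\varepsilon)$-separated orbits. There are $M^{\ell j}$ choices for these entries. By (4),

$$h_{\rm top}(n,F)\ge\frac{\ell\log M}{CT_0}\ge\frac\gamma{C'}\,\ell N^5=\frac\gamma{C'}\,\ell F^{5/8}.$$

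The choice of $\gamma$ and the threshold for $N$ were independent of $m$ and $\ell$.

**(b) and (c).** Let $n\ge529$. Choose $i\in\{0,\dots,24\}$ with $22i\equiv n\pmod{25}$, and put $\ell=(n-22i)/25$ and $m=i+\ell$. Then $n=22m+3\ell$ and $\ell\ge1$. Also $n\le528+25\ell\le553\ell$. So (a) gives the lower bound in (b).

For the upper bound, the Jacobian of the quadratic term of (1) has squared Hilbert–Schmidt norm

$$\sum_j\big(2x_{j-1}^2+(x_{j+1}-x_{j-2})^2\big)\le6|x|^2\le6nF^2$$

on the attractor. So $k$-dimensional volumes grow at rate at most $\sqrt{6kn}\,F$.

Ruelle's inequality [R1] states that the entropy of an ergodic measure is at most the sum of its positive Lyapunov exponents. An ergodic measure with $k$ positive exponents therefore has entropy at most $\sqrt{6kn}\,F$. Since $k\le n$, the variational principle gives the upper bound in (b).

The variational principle also gives an ergodic measure with entropy at least $h_{\rm top}/2$. For this measure,

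$$k\ge\frac{h_{\rm top}^2}{24nF^2}\ge\frac{nF^{-3/4}}{C''}.$$

Taking $c_0$ small enough proves all three statements. ∎
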